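\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\dimL}{\dim_{\mathrm L}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimB}{\dim_{\mathrm B}}

\title[Holonomies and non-conformal repellers]{Holonomies between consecutive Lyapunov foliations and Falconer's formula for non-linear repellers in every dimension}
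\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider strongly separated $C^{1+\beta}$ iterated function systems on $\R^d$. We show that a Gibbs measure with simple Lyapunov spectrum has dimension equal to its Lyapunov dimension, unless the derivative preserves a measurable subbundle other than the slow Oseledets bundles. It follows that Falconer's dimension formula holds for every $C^{1+\beta}$ repeller that has a dominated splitting into lines and satisfies an explicit irreducibility condition, which is open and dense. For non-linear maps, such criteria were known only for $d=2$.
\end{abstract}
\maketitle

\section{Introduction}

This paper has two goals. The first concerns sets. The dimension of a conformal repeller is the zero of a pressure function \cite{Bow}. For a non-conformal repeller $\Lambda$, Falconer \cite{Fal} introduced as a substitute the zero $s_0$ of the sub-additive pressure of the singular value function. The bound $\overline{\dim}_{\mathrm B}\Lambda\le s_0$ is now known for all $C^1$ repellers; see \cite{Zh,BCH,FS1}. The equality $\dimH\Lambda=s_0$ can fail \cite{McM}, and it is a long-standing problem to decide when it holds; see the survey \cite{CP}. Feng and Simon \cite{FS2} proved it for almost every parameter in families satisfying a transversality condition. Recently Li, Pan, Tong, and Xu \cite{LPTX} proved it for generic surface repellers. They also proved it for \emph{every} $C^{1+\beta}$ surface repeller with a dominated splitting whose strong unstable direction depends on the prehistory. As far as we know, no criterion of this second kind is available for non-linear maps in dimension three or more. We give one in every dimension: for a repeller with a dominated splitting into lines, either $\dimH\Lambda=\dimB\Lambda=s_0$, or the derivative preserves a continuous subbundle other than those forced by domination. The first alternative holds on an open and dense set of such repellers.

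The second goal concerns measures, whose expected dimension is the Lyapunov dimension. For affine systems with irreducible linear parts, this was confirmed in the plane by B\'ar\'any, Hochman, and Rapaport \cite{BHR} and in $\R^3$ by Rapaport \cite{Rap}; see Li, Pan, and Zhang \cite{LPZ} for affine systems on $\R^d$. The non-linear results are planar. Ren and Shen \cite{RS} treat graphs of Weierstrass-type functions, and \cite[Theorems C and D]{LPTX} treat Bernoulli measures of dominated systems. Our main result, Theorem \ref{thm:main}, holds in every dimension, requires no domination, and applies to Gibbs measures. It goes beyond \cite{LPTX} already for $d=2$.

Both results rest on the mechanism of Brown \cite{Br}. For a sequence of $C^{1+\beta}$ maps close to block-diagonal linear maps, he approximates the stable holonomy inside a center-stable manifold by applying $n$ of the maps, projecting linearly, and pulling back. When the center block is nearly conformal, these approximations converge and the holonomy is bi-Lipschitz. (For intermediate foliations of hyperbolic measures, the Lipschitz property goes back to \cite[Appendix]{BPS}.) We take as center a single Oseledets line $E_j$, so that bunching is automatic. The approximations then converge to a coordinate $\tau$ on the quotient of a stable leaf by the next stronger foliation. After $n$ iterates and a rescaling, the leaf is nearly a segment parametrized by $\tau$, with no subexponential loss. This precision allows us to pass to a limit of rescaled measures. A density argument shows that the limit is the product of the leafwise measure and a transverse measure. Two prehistories that agree for $n$ steps give the same limit and the same $\tau$, but different directions for the segment. A measure that is a product in both ways must be invariant under translations, and this forces the first $j-1$ directions to be filled.

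The comparison of two nearby prehistories is taken from \cite{LPTX}, which adapts an argument of Wu \cite{Wu}. In those papers it is combined with a sumset theorem. We use no additive combinatorics. The deduction of invariance from two product structures is in the spirit of the high entropy method of Einsiedler and Katok \cite{EK}.

Section \ref{sec:statement} states the main theorem and Section \ref{sec:proof} proves it. Sections \ref{sec:repellers} and \ref{sec:dense} contain the applications to repellers. We do not treat multiple Lyapunov exponents or overlaps, and the results on sets, unlike those on measures, require domination.

\section{Statement of main theorem}\label{sec:statement}

\subsection{Setup}
Let $U\subset\R^d$ be an open ball, let $\A$ be a finite set, and let $0<\beta\le1$. For $a\in\A$, let $\phi_a$ be a $C^{1+\beta}$ diffeomorphism from a neighborhood of $\overline U$ onto its image. We assume that $\phi_a(\overline U)\subset U$ and that $\|D\phi_a\|\le\kappa<1$ on $\overline U$. Fix $b>0$ with $|\phi_ay-\phi_ay'|\ge e^{-b}|y-y'|$ on $\overline U$. Let $K=\bigcup_a\phi_a(K)$ be the attractor. For a word $w=a_1\dots a_n$, write $K_w=\phi_{a_1}\circ\dots\circ\phi_{a_n}(K)$. We assume that the sets $K_a$ are pairwise disjoint, and we let $f$ be the expanding map equal to $\phi_a^{-1}$ near $K_a$.

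Let $\mu$ be an ergodic $f$-invariant probability measure on $K$, with entropy $h$ and Lyapunov exponents $0<\chi_1\le\dots\le\chi_d$. Its \emph{Lyapunov dimension} $\dimL\mu$ is the number $s\in[0,d]$ with
\[
h=\chi_1+\dots+\chi_k+(s-k)\chi_{k+1},\qquad k=\lfloor s\rfloor .
\]
The right side is convex in $s$, so for every $1\le j\le d$
\begin{equation}\label{eq:dimL}
\dimL\mu\le \frac1{\chi_j}\Big(h+\sum_{i<j}(\chi_j-\chi_i)\Big).
\end{equation}

Let $\Omega=\A^\N\times K$ and $T(\xi,x)=(\sigma\xi,\phi_{\xi_1}x)$, where $\sigma$ is the shift. We regard $\xi$ as a prehistory of $x$ under $f$. Let $\PP$ be the $T$-invariant measure projecting to $\mu$, and let $\PP_x$ be the conditional law of $\xi$ given $x$. The cocycle $A(\xi,x)=D_x\phi_{\xi_1}$ over $(T,\PP)$ has exponents $-\chi_i$. We consider three hypotheses.
\begin{enumerate}
\item[(H1)] There is $C_0$ with $\mu(K_{vw})\le C_0\,\mu(K_v)\mu(K_w)$ for all words $v,w$.
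\item[(H2)] $\chi_1<\dots<\chi_d$.
\end{enumerate}
Bernoulli measures and Gibbs measures of H\"older potentials satisfy (H1). Under (H2), let $E_i(\xi,x)$ be the Oseledets line of $-\chi_i$. The \emph{slow bundle} $S_i=E_1\oplus\dots\oplus E_i$ depends only on $x$.
\begin{enumerate}
\item[(H3)] For every $j$ and $\mu$-a.e.\ $x$, no proper subspace of $S_j(x)$ contains $E_j(\xi,x)$ for $\PP_x$-a.e.\ $\xi$.
\end{enumerate}

\subsection{Dimension of irreducible measures}
We write $\dim\mu=s$ if $\log\mu(B(x,\rho))/\log\rho\to s$ as $\rho\to0$ for $\mu$-a.e.\ $x$.

\begin{theorem}\label{thm:main}
If $\mu$ satisfies \textup{(H1)}, \textup{(H2)}, and \textup{(H3)}, then $\dim\mu=\dimL\mu$.
\end{theorem}

\begin{corollary}\label{cor:dichotomy}
If $\mu$ satisfies \textup{(H1)} and \textup{(H2)}, then either $\dim\mu=\dimL\mu$, or $Df$ preserves a $\mu$-measurable subbundle other than $S_0,\dots,S_d$.
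\end{corollary}

Indeed, let $V_j(x)$ be the smallest subspace containing $E_j(\xi,x)$ for $\PP_x$-a.e.\ $\xi$. Then $D_xf\,V_j(x)\subset V_j(fx)$ almost everywhere. By ergodicity, $V_j$ has constant dimension and is invariant. If (H3) fails for $j$, then $V_j$ is a proper subbundle of $S_j$ that is not contained in $S_{j-1}$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By \cite{FS1}, the upper local dimension of $\mu$ is at most $\dimL\mu$ almost everywhere. We may therefore assume that $h>0$, and we must prove the lower bound.

\subsection{Approximate holonomies}
Given $\xi\in\A^\N$ and $y\in K$, write $y_k=\phi_{\xi_k}\circ\dots\circ\phi_{\xi_1}(y)$. For $\omega=(\xi,x)$ and any $y,y'\in K$, the points $x_k,y_k,y_k'$ are within $C\kappa^k$ of each other. Hence
\begin{equation}\label{eq:pert}
y'_{k+1}-y_{k+1}=\big(A(T^k\omega)+B_k\big)(y'_k-y_k),\qquad\|B_k\|\le C\kappa^{\beta k}.
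\end{equation}
An exponentially decaying perturbation of a Lyapunov regular sequence of invertible matrices has the same exponents \cite[Theorem 4.1]{Rue}. So if $\omega$ is Oseledets regular and $y\ne y'$, then $\frac1k\log|y_k'-y_k|$ converges to one of the numbers $-\chi_i$. Define the \emph{leaves}
\[
W_j(\xi,y)=\big\{y'\in K:\ \lim\tfrac1k\log|y'_k-y_k|\le-\chi_j\big\},\qquad W_{d+1}(\xi,y)=\{y\}.
\]
Note that $W_1(\xi,y)=K$.

Choose measurable unit vectors $e^i(\omega)\in E_i(\omega)$. For $k\in\Z$, write $A^k(\omega)e^i(\omega)=r^i_ke^i_k$ with $r^i_k>0$ and $|e^i_k|=1$. Fix $\theta<1$ close to $1$, and then any $\epsilon>0$ small enough that
\[
e^{10d\epsilon}\kappa^\beta\le\theta^2,\qquad e^{10d\epsilon-(\chi_{i+1}-\chi_i)}\le\theta^2,\qquad e^{3\epsilon}\theta<1 .
\]
Let $\Gamma_L$ be the set of regular $\omega$ with the following two properties for all $k\in\Z$. First, $|\log r^i_k+k\chi_i|\le L+\epsilon|k|$ for all $i$. Second, the coordinates of a unit vector in the basis $(e^i_k)_i$ are at most $e^{L+\epsilon|k|}$ in modulus. These sets exhaust the regular points. We call $(\omega,n)$ \emph{good} if $\omega$ and $T^n\omega$ lie in $\Gamma_L$. Constants $C$ may depend on $\epsilon$ and $L$.

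Fix $1\le j\le d$. Given $\omega$ and a pair $y,y'\in K$, define $u_k=(u^i_k)_i$ by
\[
y'_k-y_k=r^j_k\sum_iu^i_ke^i_k,\qquad |u_k|=\max_i|u^i_k| .
\]
Thus $u^j_k$ is obtained by applying $k$ maps, projecting linearly to $E_j$, and pulling back by the derivative. It is our version of the $k$th approximate holonomy of \cite{Br}. We also put
\[
q^i(k,l)=\frac{r^i_l/r^i_k}{r^j_l/r^j_k}.
\]
Finally, fix $x_*\in K$, and let $\rho_n(\xi)$ be the $j$th largest singular value of $D_{x_*}(\phi_{\xi_n}\circ\dots\circ\phi_{\xi_1})$. It depends only on $\xi_1,\dots,\xi_n$, it decreases with $n$, and it is at least $e^{-bn}$.

\subsection{Convergence of the approximate holonomies}
Part (ii) of the next lemma is a pointwise form of the Lipschitz property in \cite{Br}. We also need pairs that are only close to a common leaf, so we give a proof. It is the variation of constants argument of Levinson's theorem; compare \cite{BL}.

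\begin{lemma}\label{lem:hol}
\textup{(i)} Let $(\omega,n)$ be good, let $y,y'\in K$, and put $R=1+\max_{i<j}|u^i_n|$. Then for $0\le k\le n$ we have $|u_k|\le CR$ and
\begin{align*}
|u^i_k|&\le CR\theta^k &&(i>j),\\
|u^j_k-u^j_n|&\le CR\theta^k,\\
|u^i_k|&\le q^i(k,n)^{-1}|u^i_n|+CR\theta^k&&(i<j).
\end{align*}

\textup{(ii)} Let $\omega=(\xi,x)\in\Gamma_L$ and $y'\in W_j(\xi,y)$. Then $|u_k|\le C$, the limit $\tau_\omega(y,y')=\lim_k u^j_k$ exists, and
\[
|u^j_k-\tau_\omega(y,y')|\le C\theta^k,\qquad |u^i_k|\le C\theta^k\quad(i\ne j).
\]
Moreover, $\tau_\omega(y,y')=0$ if and only if $y'\in W_{j+1}(\xi,y)$.

\textup{(iii)} If $(\omega,n)$ is good, then $C^{-1}\le\rho_n/r^j_n\le C$.
\end{lemma}

\begin{proof}
Let $0\le k\le l$. By the definition of $\Gamma_L$, the quantities $q^i(k,l)$ for $i>j$ and $q^i(k,l)^{-1}$ for $i<j$ are at most $Ce^{4\epsilon k}\theta^{2(l-k)}$. If $T^n\omega\in\Gamma_L$, then also $q^i(k,n)^{-1}\le C$ for $i<j$ and $k\le n$. In coordinates, \eqref{eq:pert} reads
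\[
u^i_{k+1}=q^i(k,k+1)u^i_k+c^i_k,\qquad |c^i_k|\le Ce^{\epsilon k}\kappa^{\beta k}|u_k|.
\]
Hence, for $k_0\le k\le n$,
\begin{align}
u^i_k&=q^i(k_0,k)u^i_{k_0}+\sum_{l=k_0}^{k-1}q^i(l+1,k)\,c^i_l&&(i\ge j),\label{eq:fwd}\\
u^i_k&=q^i(k,n)^{-1}u^i_n-\sum_{l=k}^{n-1}q^i(k,l+1)^{-1}c^i_l&&(i<j).\label{eq:bwd}
\end{align}
The $l$th term of either sum is at most $C_1\theta^{2l}|u_l|$, where $C_1$ depends only on $\epsilon$ and $L$. For $i>j$ it is at most $C\theta^{2k}|u_l|$. Fix $k_0$ with $C_1\sum_{l\ge k_0}\theta^{2l}\le\frac14$. Then $|u_k|\le C$ for $k\le k_0$.

(i) Let $M=\max_{k_0\le k\le n}|u_k|$. The two formulas give $M\le CR+M/4$, so $|u_k|\le CR$ for all $k\le n$. The other bounds follow from \eqref{eq:fwd} started at time $0$, from \eqref{eq:fwd} between the times $k$ and $n$, and from \eqref{eq:bwd}, respectively.

(ii) Here $|u_k|=O(e^{3\epsilon k})$. So the sums converge, and the first term of \eqref{eq:bwd} tends to $0$ as $n\to\infty$. It follows that $(u_k)$ is bounded. The argument for (i) now applies with $n=\infty$ and $R=1$. If $\tau_\omega(y,y')\neq0$, then $|y_k'-y_k|$ has exponent exactly $-\chi_j$. Otherwise $|u_k|\le C\theta^k$, so the exponent is smaller than $-\chi_j$, and $y'\in W_{j+1}(\xi,y)$.

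(iii) The derivatives along the orbit of $x_*$ also have the form $A(T^k\omega)+B_k$ with $\|B_k\|\le C\kappa^{\beta k}$. Apply \eqref{eq:fwd} to their $i$th exterior powers, in the basis of wedge products, with $e^1_k\wedge\dots\wedge e^i_k$ in the role of $e^j_k$. There are no slower directions, and the choice of $\epsilon$ allows for the factor $d$ in the exponents. Every solution satisfies $M\le C|u_{k_0}|+M/4$. The solution equal to the leading basis vector at time $k_0$ satisfies $M\le 1+M/4$, so its leading coordinate stays above $\frac12$. Hence the product of the $i$ largest singular values at time $n$ is comparable to $r^1_n\cdots r^i_n$. Divide the cases $i=j$ and $i=j-1$.
\end{proof}

\subsection{The critical index}
Let $\QQ$ be the product of the two marginals of $\PP$. By (H1),
\begin{equation}\label{eq:PQ}
\PP\le C_0\,\QQ .
\end{equation}
For almost every $\xi$ there is a regular point $(\xi,x)$, and then all leaves $W_j(\xi,y)$ are compact by Lemma \ref{lem:hol}(ii). The sets $\{\xi\}\times W_j(\xi,y)$ are the classes of a Borel equivalence relation with compact classes. They therefore form a measurable partition $\zeta_j$.

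\begin{lemma}\label{lem:index}
There is an index $j$ with the following properties.

\textup{(a)} Some Borel set $\Omega_0$ with $\PP(\Omega_0)=1$ meets each element of $\zeta_{j+1}$ in at most one point.

\textup{(b)} Let $\mu_\omega$ be the conditional measure of $\QQ$ on the element of $\zeta_j$ through $\omega=(\xi,x)$, viewed as a measure on $W_j(\xi,x)$. For $\PP$-a.e.\ $\omega$, the image of $\mu_\omega$ under $y\mapsto\tau_\omega(x,y)$ is not carried by a finite set.
\end{lemma}

\begin{proof}
Let $\alpha$ be the partition of $\Omega$ according to which $K_a$ contains $x$. Then $T\zeta_i=\zeta_i\vee\alpha$. Consider the conditional measures of $\PP$ on $\zeta_i$, and let $m(\omega)$ and $p(\omega)$ be the conditional masses of $\{\omega\}$ and of $\alpha(\omega)$. We have $m(T\omega)=p(T\omega)m(\omega)$, so $m$ is almost everywhere constant by ergodicity. If $m>0$, then $p=1$. In that case $\zeta_i=T^n\zeta_i$ modulo null sets for all $n$, and so $m=1$. Thus these conditional measures are either almost all non-atomic or almost all Dirac masses.

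They are Dirac masses for $i=d+1$. They are not for $i=1$, because $h=H_\PP(\alpha\mid\zeta_1)>0$. Let $j$ be the largest index for which they are non-atomic. Then (a) holds.

We have $\tau_\omega(x,y')-\tau_\omega(x,y)=\tau_\omega(y,y')$. By (a) and Lemma \ref{lem:hol}(ii), the function $\tau_\omega(x,\cdot)$ is injective on a set of full measure for the conditional measure of $\PP$ on $\zeta_j(\omega)$. That measure is non-atomic, and by \eqref{eq:PQ} it is absolutely continuous with respect to $\mu_\omega$. This gives (b).
\end{proof}

We fix this $j$ from now on, and we choose $\omega\mapsto\mu_\omega$ to be Borel and constant on elements of $\zeta_j$. For $\omega=(\xi,x)$, define
\[
\Delta_n(y)=\frac{y_n-x_n}{\rho_n},\qquad M_n(R)=\mu\{y:|\Delta_n(y)|\le R\},\qquad Y_n=M_n(1).
\]
Let $\nu_n$ be the image of $\mu/Y_n$ under the map $y\mapsto(\Delta_n(y),y)\in\R^d\times K$. All of these objects depend only on $x$ and $\xi_1,\dots,\xi_n$. Probabilities and expectations refer to $\PP$. Steps 1--3 are devoted to proving that
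\begin{equation}\label{eq:goal}
\liminf_{n\to\infty}\frac1n\,\EE(-\log Y_n)\ge\Sigma:=\sum_{i<j}(\chi_j-\chi_i).
\end{equation}
This is trivial for $j=1$, so in those steps we assume that $j\ge2$.

\subsection{Step 1: The rescaled measures are asymptotically products}

\begin{lemma}\label{lem:cover}
There is $C_2$ such that, for all $n$, all $R\ge1$, and all Borel $F\ge0$ on $\Omega$,
\[
\EE\Big(\frac1{Y_n}\int_{|\Delta_n(y)|\le R}F(\xi,y)\,d\mu(y)\Big)\le C_2R^d\int F\,d\QQ .
\]
In particular, $\EE(M_n(R)/Y_n)\le C_2R^d$.
\end{lemma}

\begin{proof}
A ball $B$ of radius $R\rho$ in $\R^d$ is covered by $O(R^d)$ sets of diameter at most $\rho$. So for every finite measure $\lambda$ we have $\int_B\lambda(\overline B(z,\rho))^{-1}d\lambda(z)=O(R^d)$. For fixed $\xi$, apply this with $\rho=\rho_n$ to the image $\lambda$ of $\mu$ under $y\mapsto y_n$. Then use Fubini's theorem and \eqref{eq:PQ}.
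\end{proof}

Let $\pi(\omega)$ be the projection onto $S_{j-1}$ along $E_j(\omega)\oplus\dots\oplus E_d(\omega)$. For $g\in C(K)$, put $\bar g(\omega)=\int g\,d\mu_\omega$.

\begin{lemma}\label{lem:product}
For all $\psi\in C_c(\R^d)$ and $g\in C(K)$, the random variables
\[
D_n(\psi,g)=\int\psi\big(\pi(T^n\omega)v\big)\,\big(g(y)-\bar g(\omega)\big)\,d\nu_n(v,y)
\]
tend to $0$ in probability.
\end{lemma}

\begin{proof}
It is enough to fix $L$ and work on the event that $(\omega,n)$ is good. Put $\Psi(y)=\psi(\pi(T^n\omega)\Delta_n(y))$. By parts (ii) and (iii) of Lemma \ref{lem:hol}, the map $\pi(T^n\omega)\Delta_n$ varies by at most $C\theta^n$ on each leaf $W_j(\xi,y)$. So the oscillation of $\Psi$ on each leaf is $o(1)$, uniformly. By part (i), there is $R=R(L,\psi)$ such that $\Psi$ vanishes on the leaf of $y$ unless $|\Delta_n(y)|\le R$. Integrating first along leaves, we obtain
\begin{equation}\label{eq:Dn}
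|D_n(\psi,g)|\le o(1)\frac{M_n(R)}{Y_n}+\frac{\|\psi\|_\infty}{Y_n}\int_{|\Delta_n(y)|\le R}|\bar g(\xi,y)-\bar g(\omega)|\,d\mu(y).
\end{equation}
The first term tends to $0$ in probability by Lemma \ref{lem:cover}.

Given $\eta>0$, choose a compact set $Z\subset\Omega$ with $\QQ(Z)>1-\eta$ on which $\bar g$ is continuous. By Lemma \ref{lem:cover}, the points $y$ with $(\xi,y)\notin Z$ contribute $O(\eta)$ in expectation to the second term of \eqref{eq:Dn}. Now fix $\omega\in Z$, and let $n\to\infty$ along good times. If $|\Delta_n(y)|\le R$, then the pair $x,y$ satisfies $|u_k|\le C$ for all $k\le n$, by Lemma \ref{lem:hol}(i). So every limit of such points $y$ lies in $W_j(\xi,x)$, where $\bar g(\xi,\cdot)$ equals $\bar g(\omega)$. Hence the integrand tends to $0$ uniformly over those $y$ with $(\xi,y)\in Z$. Since $M_n(R)/Y_n$ is bounded in expectation, $\PP(Z)\ge1-C_0\eta$, and $\eta$ is arbitrary, the lemma follows.
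\end{proof}

\subsection{Step 2: The limits are invariant under translations}

\begin{proposition}\label{prop:key}
For every $\eta>0$ there is $C_\eta\ge 1$ with the following property. For every $m\ge1$ and all sufficiently large $n$, with probability at least $1-4\eta$,
\begin{equation}\label{eq:key}
\frac{Y_{n+m}}{Y_n}\le C_\eta\prod_{i<j}q^i(n,n+m)^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $z$ with law $\mu$. Given $z$, choose $N$ independent prehistories with law $\PP_z$. This produces points $\tilde\omega^1,\dots,\tilde\omega^N\in\Omega$ lying over $z$. Put $\omega^l=T^{-n}\tilde\omega^l$. Each $\omega^l$ has law $\PP$. All of them have the same point $x$ and the same symbols $\xi_1,\dots,\xi_n$, so they have the same $\Delta_n$, $Y_n$, and $\nu_n$.

By (H3), we can fix $N$ and $c>0$ so that with probability at least $1-\eta$:
\begin{enumerate}
\item[(a)] some $j$ of the vectors $e^j(\tilde\omega^l)$ span a parallelepiped of volume at least $c$.
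\end{enumerate}
Next fix $L$ and a compact set $G\subset\Gamma_L$ with $\PP(G)>1-\eta/(2N+1)$. We require that the $e^i$ and $\omega\mapsto\mu_\omega$ be continuous on $G$, and that the conclusion of Lemma \ref{lem:index}(b) hold at each point of $G$. With probability at least $1-\eta$:
\begin{enumerate}
\item[(b)] all the points $\omega^l$ and $\tilde\omega^l$, and the point $T^m\tilde\omega^1$, lie in $G$.
\end{enumerate}
Put $H_R=2^RC_2R^d/\eta$. By Lemma \ref{lem:cover}, with probability at least $1-\eta$:
\begin{enumerate}
\item[(c)] $M_n(R)\le H_RY_n$ for every integer $R\ge1$.
\end{enumerate}
Let $(\psi_s,g_s)_{s\in\N}$ be a dense family of pairs of test functions. By Lemma \ref{lem:product}, there is a sequence $s_n\to\infty$ such that, with probability tending to $1$:
\begin{enumerate}
\item[(d)] $|D_n(\psi_s,g_s)|\le1/s_n$ at every $\omega^l$, for all $s\le s_n$.
\end{enumerate}

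Fix $m$, and take any sequence of configurations satisfying (a)--(d) with $n\to\infty$. It suffices to show that, along a subsequence, \eqref{eq:key} holds at $\omega^1$ with a constant depending only on $L$ and the $H_R$.

\emph{Passing to the limit.} Along a subsequence, the points $\omega^l$ converge in $G$. They have a common limit $\omega=(\xi,x)$, since they share their first $n$ symbols. We may also assume that $\tilde\omega^l\to\bar\omega^l\in G$. The spaces $S_i(\bar\omega^l)=:S_i$ do not depend on $l$. Write $\pi_l=\pi(\bar\omega^l)$. By Lemma \ref{lem:hol}(iii), we may assume that the vectors $(r^j_n/\rho_n)e^j_n$ associated with $\omega^l$ converge to a non-zero vector $v_l\in E_j(\bar\omega^l)$, with $|v_l|\le C$. By (a), the $v_l$ span $S_j$. By (c), we may assume that $\nu_n$ converges vaguely to a Radon measure $\nu$. It is non-zero, because $\nu_n\{|v|\le1\}=1$.

Let $(v,y)$ lie in the support of $\nu$. It is a limit of points $(\Delta_n(y^{(n)}),y^{(n)})$. Apply Lemma \ref{lem:hol}(i) to $\omega^l$ and the pair formed by its base point and $y^{(n)}$. For each fixed $k$, the vector $u_k$ depends continuously on $\omega^l\in G$ and on the pair. Letting $n\to\infty$ and then $k\to\infty$, we find that $y\in W_j(\xi,x)$ and that
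\begin{equation}\label{eq:support}
v=\pi_lv+\tau(y)\,v_l,\qquad\text{where }\tau(y)=\tau_\omega(x,y).
\end{equation}
The function $\tau$ is the same for all $l$, and $|\tau|\le C$.

On the support of $\nu_n$ we have $|v|\le C(1+|\pi(\tilde\omega^l)v|)$, by Lemma \ref{lem:hol}(i). So we may pass to the limit in (d). It shows that the image of $\nu$ under $(v,y)\mapsto(\pi_lv,y)$ is a product $\lambda_l\times\mu_\omega$, where $\lambda_l$ is a non-zero Radon measure on $S_{j-1}$. Combining this with \eqref{eq:support}, we obtain for every $l$
\[
\nu=\int\big(\lambda_l*\delta_{\tau(y)v_l}\big)\times\delta_y\;d\mu_\omega(y).
\]

\emph{Invariance.} By uniqueness of disintegration, for $\mu_\omega$-a.e.\ $y$ we have
\[
\lambda_l=\lambda_1*\delta_{\tau(y)(v_1-v_l)} .
\]
By Lemma \ref{lem:index}(b), the values $\tau(y)$ that occur here form an infinite bounded set. Their differences therefore generate a dense subgroup of $\R$. The translations preserving $\lambda_1$ form a closed subgroup of $S_{j-1}$, so this subgroup contains each line $\R(v_1-v_l)$. Since the $v_l$ span $S_j$, these lines span $S_{j-1}$. Hence $\lambda_1$ is a multiple of Lebesgue measure on $S_{j-1}$. By \eqref{eq:support} and (c), the multiple is bounded in terms of $L$ and the $H_R$.

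\emph{The estimate.} At $\omega^1$, the numbers $q^i(n,n+m)^{-1}$ equal $(r^j_m/r^i_m)(\tilde\omega^1)$. They converge to $p_i=(r^j_m/r^i_m)(\bar\omega^1)>0$. Suppose that $|\Delta_{n+m}(y)|\le1$. The pair $(\omega^1,n+m)$ is good, so Lemma \ref{lem:hol} applies with $k=n$. It shows that $|\Delta_n(y)|\le C$, and that for $i<j$ the $E_i(\tilde\omega^1)$-component of $\Delta_n(y)$ has length at most $Cp_i+o(1)$. Therefore $\limsup Y_{n+m}/Y_n$ is at most the $\lambda_1$-measure of a parallelepiped with sides of length $2Cp_i$, $i<j$. This measure is at most a constant times $\prod_{i<j}p_i$, and the constant does not depend on $m$.
\end{proof}

\subsection{Step 3: Decay of $Y_n$}
We now prove \eqref{eq:goal}. If $X\ge0$ and $\PP(\mathcal E)\le\eta$, then Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int_{\mathcal E}\log^+X\,d\PP\le\eta\log(1+\EE X/\eta).
\end{equation}
We always have $Y_{n+m}\le M_n(e^{bm})$. We also have $M_n(R)=1$ for $R\ge e^{bn}\operatorname{diam}U$. So Lemma \ref{lem:cover} gives
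\begin{equation}\label{eq:crude}
\EE(Y_{n+m}/Y_n)\le Ce^{dbm},\qquad\EE(1/Y_n)\le Ce^{dbn}.
\end{equation}
Moreover, $|\log q^i(n,n+m)|\le bm$ and $\EE\log q^i(n,n+m)=m(\chi_j-\chi_i)$.

Take logarithms in \eqref{eq:key} where it holds, and use \eqref{eq:jensen} and \eqref{eq:crude} elsewhere. For all large $n$ we obtain
\[
\EE\log Y_{n+m}-\EE\log Y_n\le-m\Sigma+8db\,\eta m+C'_\eta,
\]
where $C_\eta'$ does not depend on $m$. Sum over $n$ in each residue class modulo $m$. Letting $m\to\infty$ and then $\eta\to0$ gives \eqref{eq:goal}.

\subsection{Step 4: From entropy to dimension}
Let $\D$ be a partition of $\R^d$ into congruent cubes of diameter $\rho=e^{-n(\chi_j+2\epsilon)}$. Let $\alpha^k$ be the partition of $K$ into the sets $K_w$ with $|w|=k$. Then
\begin{equation}\label{eq:chain}
H_\mu(\D)=H_\mu(\alpha^n)+H_\mu(\D\mid\alpha^n)-H_\mu(\alpha^n\mid\D),\qquad H_\mu(\alpha^n)\ge nh .
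\end{equation}
Under $\PP$, the point $x_k$ has law $\mu$ and lies in $K_{\xi_k\dots\xi_1}$. By Lemma \ref{lem:hol}(iii),
\begin{equation}\label{eq:scale}
\rho\le Ce^{-\epsilon n}\rho_k\qquad\text{whenever }k\le n\text{ and }(\omega,k)\text{ is good.}
\end{equation}

\begin{claim}\label{claim:one}
$H_\mu(\D\mid\alpha^n)\ge n\Sigma-o(n)$.
\end{claim}

\begin{proof}
The left side is the expectation of $-\log\big(\mu(\D(x_n)\cap K_w)/\mu(K_w)\big)$, where $w=\xi_n\dots\xi_1$. This function is non-negative. By (H1), it is at least $-\log Y_n-\log C_0$ on the event $\{\rho\le\rho_n\}$. By \eqref{eq:scale}, the probability of this event tends to $1$. By \eqref{eq:jensen} and \eqref{eq:crude}, its complement contributes $o(n)$ to $\EE(-\log Y_n)$. Now apply \eqref{eq:goal}.
\end{proof}

\begin{claim}\label{claim:two}
$H_\mu(\alpha^n\mid\D)=o(n)$.
\end{claim}

\begin{proof}
Given $\eta>0$, choose $L$ and a compact set $G\subset\Omega_0\cap\Gamma_L$ with $\PP(G)>1-\eta$ on which the $e^i$ are continuous. We assert that there are $k_1$ and $\delta>0$ with the following property. Suppose that $k\ge k_1$, that $(\xi,x)$, $T^k(\xi,x)$, and $(\xi',y)$ lie in $G$, that $\xi$ and $\xi'$ share their first $k$ symbols, and that $|y_k-x_k|\le\delta\rho_k$. Then $x$ and $y$ lie in the same $K_a$.

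If not, take counterexamples with $k\to\infty$ and $\delta\to0$, and pass to a limit. We obtain points $(\xi,x)$ and $(\xi,y)$ of $G$ with $x\ne y$. By Lemma \ref{lem:hol}(i), this pair satisfies $|u_l|\le C$ and $|u^j_l|\le C\theta^l$ for all $l$. Then $y\in W_{j+1}(\xi,x)$ by Lemma \ref{lem:hol}(ii). This contradicts the choice of $\Omega_0$.

Let $n$ be large and $k_1\le k<n$. By the assertion and \eqref{eq:scale}, on the event $\{\omega\in G,\ T^k\omega\in G\}$ the set $K_a$ containing $x$ is determined by $\xi_1,\dots,\xi_k$ and $\D(x_k)$. This event has probability at least $1-2\eta$. So for small $\eta$,
\[
H_\mu(\alpha^{k+1}\mid\alpha^k\vee\D)\le-2\eta\log(2\eta)-(1-2\eta)\log(1-2\eta)+2\eta\log\#\A .
\]
Sum over $k$ and let $\eta\to0$.
\end{proof}

It remains to know that $\dim\mu$ exists. We use the following theorem. For an ergodic measure of a $C^{1+\beta}$ diffeomorphism of a compact manifold, the conditional measures on stable manifolds have a local dimension that is almost everywhere constant. This is \cite[Proposition 7.3.1]{LY} for $C^2$ maps, and it is extended to $C^{1+\beta}$ maps in \cite{BPS,Br}. (See \cite{BRH} for more general contracting systems.)

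Choose disjoint closed intervals $I_a\subset(0,1)$ of length less than $e^{-b}$, and affine bijections $\ell_a,\ell_a'\colon[0,1]\to I_a$. On $\overline U\times[0,1]\times I_a$, define
\[
F(x,t,t')=\big(\phi_ax,\ \ell_at,\ (\ell'_a)^{-1}t'\big).
\]
Choose the orientations of the $\ell_a$ so that $F$ preserves orientation. The map $F$ sends disjoint cells to disjoint cells, so it extends to a $C^{1+\beta}$ diffeomorphism of the sphere $S^{d+2}$. It has a horseshoe conjugate to $(\Omega,T)$. On this horseshoe, $t'$ encodes $\xi$, and $t$ is a Lipschitz function of $x\in K$. Hence the conditional measures on local stable manifolds are bi-Lipschitz images of the conditional laws of $x$ given $\xi$. By \eqref{eq:PQ}, these laws are absolutely continuous with respect to $\mu$. By the differentiation theorem for measures, $\mu$ has the same local dimension as they do at their typical points. So $\dim\mu$ exists.

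It follows that $H_\mu(\D)/\log(1/\rho)\to\dim\mu$; see \cite{Yo}. By \eqref{eq:chain} and the two claims,
\[
\dim\mu\ge\frac{h+\Sigma}{\chi_j+2\epsilon}.
\]
The index $j$ does not depend on $\epsilon$. Letting $\epsilon\to0$ and using \eqref{eq:dimL}, we obtain $\dim\mu\ge\dimL\mu$. This proves Theorem \ref{thm:main}. \qed

\section{Falconer's formula for repellers}\label{sec:repellers}

Let $f$ be a $C^{1+\beta}$ map of a $d$-dimensional Riemannian manifold $M$. A \emph{repeller} is a compact set $\Lambda=f(\Lambda)$ on which $Df$ is uniformly expanding and $f$ is topologically transitive, and which is the set of points whose forward orbit stays in some neighborhood of $\Lambda$. Local inverse branches of $f$ then preserve $\Lambda$. We use standard facts about such maps from \cite[Chapter 4]{PU}. In particular, finitely many forward images of any non-empty open subset of $\Lambda$ cover $\Lambda$.

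We call $\Lambda$ \emph{totally dominated} if, over the space of prehistories $\hat x$, there is a continuous invariant splitting into lines $E_1(\hat x)\oplus\dots\oplus E_d(\hat x)$ with
\[
\|Df^n|E_i\|\le C\lambda^n\|Df^n|E_{i+1}\|\qquad\text{for some }\lambda<1 .
\]
The bundles $S_i=E_1\oplus\dots\oplus E_i$ depend only on $x$, and they are H\"older continuous. Let $\gamma_i(x)$ be the logarithm of the norm of $D_xf$ on $S_i/S_{i-1}$, and put
\[
\Phi_s=-\gamma_1-\dots-\gamma_k-(s-k)\gamma_{k+1},\qquad k=\lfloor s\rfloor .
\]
The logarithms of the singular values of $Df^n$ differ from the Birkhoff sums of the $\gamma_i$ by a bounded amount. So Falconer's number $s_0$ is the zero of the topological pressure $P(f,\Phi_s)$.

Let $V_j(x)$ be the span of the lines $E_j(\hat x)$ over all prehistories of $x$. We call $\Lambda$ \emph{twisted} if $V_j(x)=S_j(x)$ for every $j$ at some point $x$. For $d=2$ this is the $su$-non-integrability of \cite{LPTX}.

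\begin{theorem}\label{thm:rep}
If $\Lambda$ is totally dominated and twisted, then $\dimH\Lambda=\dimB\Lambda=s_0$.
\end{theorem}

\begin{lemma}\label{lem:span}
Each $V_j$ is a continuous $Df$-invariant subbundle of constant dimension.
\end{lemma}

\begin{proof}
Every prehistory of $x$ continues to nearby points of $\Lambda$, so $\dim V_j$ is lower semicontinuous. Also $D_xf\,V_j(x)\subset V_j(fx)$. The set where $\dim V_j$ is maximal is therefore open and forward invariant, so it is all of $\Lambda$. Invariance follows. Continuity follows because $V_j$ is locally spanned by finitely many continuous line fields.
\end{proof}

Thus a twisted repeller has $V_j=S_j$ everywhere, and Theorem \ref{thm:rep} has the following consequence.

\begin{corollary}
For a totally dominated repeller, either $\dimH\Lambda=\dimB\Lambda=s_0$, or $Df$ preserves a continuous subbundle of $T_\Lambda M$ other than $S_0,\dots,S_d$.
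\end{corollary}

We first treat the systems of Section \ref{sec:statement}.

\begin{proposition}\label{prop:gibbs}
Suppose that the attractor $K$ of Section \ref{sec:statement} is a totally dominated and twisted repeller for $f$. Then every Gibbs measure $\mu$ of a H\"older potential satisfies $\dim\mu=\dimL\mu$. In particular, the Gibbs measure of $\Phi_{s_0}$ has dimension $s_0=\dimH K$.
\end{proposition}

\begin{proof}
The Gibbs property gives (H1), and domination gives (H2). The measures $\PP_x$ have full support, so (H3) follows from Lemma \ref{lem:span} and the continuity of $E_j$. The exponents of $\mu$ are the numbers $\int\gamma_i\,d\mu$. The Gibbs measure of $\Phi_{s_0}$ satisfies $h+\int\Phi_{s_0}\,d\mu=0$, which says that $\dimL\mu=s_0$. Finally, $\overline{\dim}_{\mathrm B}K\le s_0$ by \cite{FS1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
By \cite{FS1}, $\overline{\dim}_{\mathrm B}\Lambda\le s_0$. Let $0\le s<s_0$, so that $P(f,\Phi_s)>0$. We show that $\dimH\Lambda>s$.

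Fix a periodic point $p$ and a small ball $U$ centered at $p$ in a chart. Let $N$ be a large multiple of the period of $p$. Let $\A_N$ be the set of inverse branches $\phi$ of $f^N$ on $\overline U$ with $\phi(p)\in\Lambda$ and $\phi(\overline U)\subset U$. Distinct branches have disjoint images. So $\A_N$ is a system as in Section \ref{sec:statement}. Its attractor $K$ contains $p$, is contained in $\Lambda$, and is totally dominated for $f^N$.

There is a multiple $N_1$ of the period such that $f^{N_1}$ maps $\Lambda\cap\frac12U$ onto the mixing component of $p$. Hence, for large $N$, every inverse branch of length $N-N_1$ at $p$ along $\Lambda$ extends to an element of $\A_N$. This has two consequences.

First, by Lemma \ref{lem:span}, there are finitely many prehistories of $p$ whose lines $E_j$ span $S_j(p)$ for every $j$. Their first $N-N_1$ steps are realized by prehistories of $p$ in $K$. By continuity of the splitting, $K$ is twisted for large $N$.

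Second, write $\Phi^{(N)}_s$ for the $N$th Birkhoff sum, and put $Z_N=\sum_{\phi\in\A_N}\exp\Phi_s^{(N)}(\phi(p))$. The pressure is the growth rate of the corresponding sums over all preimages of $p$ in $\Lambda$. So $\frac1N\log Z_N\to P(f,\Phi_s)>0$.

Let $\mu$ be the Bernoulli measure on $K$ with weights $Z_N^{-1}\exp\Phi_s^{(N)}(\phi(p))$. The oscillation of $\Phi_s^{(N)}$ on each $\phi(K)$ is bounded independently of $N$. So for large $N$,
\[
h_\mu(f^N)+\int\Phi^{(N)}_s\,d\mu\ge\log Z_N-O(1)>0 .
\]
This says that $\dimL\mu>s$. By Proposition \ref{prop:gibbs}, $\dimH\Lambda\ge\dim\mu>s$.
\end{proof}

\section{The formula holds on an open and dense set}\label{sec:dense}

A totally dominated repeller $\Lambda$ of $f$ has a continuation $\Lambda_g$ for every $g$ that is $C^1$ close to $f$. The continuation is totally dominated, and its splitting depends continuously on $g$.

\begin{theorem}
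Let $1<r\le\infty$, and let $\Lambda$ be a totally dominated repeller of a $C^r$ map $f$. Then $\dimH\Lambda_g=\dimB\Lambda_g=s_0(g)$ for all $g$ in an open and dense subset of a $C^r$ neighborhood of $f$.
\end{theorem}

\begin{proof}
If $\Lambda$ is a periodic orbit, then all three numbers vanish. Otherwise, by Theorem \ref{thm:rep}, it suffices to show that being twisted is an open and dense condition. It is open, because it is witnessed by finitely many prehistories of one point.

For density, it is enough to perturb $f$ itself. Let $p$ be a periodic point. Choose $d$ distinct orbits in $\Lambda$ that land on $p$ in the future and converge to the orbit of $p$ in the past, none of them periodic. They give prehistories $\hat p^1,\dots,\hat p^d$ of $p$. Sufficiently far back, the $l$th orbit contains a point $z_l$ that lies on none of the others. This point is isolated in the closure of the union of the $d$ orbits.

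Let $g=f\circ\Theta$, where $\Theta$ is a diffeomorphism $C^r$ close to the identity that fixes each $z_l$ and is supported in small balls around these points. The orbit of $p$ and the $d$ chosen orbits persist, and the spaces $S_j(p)$ do not change. The flag $F^l_j=E_j(\hat p^l)\oplus\dots\oplus E_d(\hat p^l)$, $1\le j\le d$, is determined by the derivatives along $\hat p^l$. As the matrices $D_{z_l}\Theta$ vary near the identity, these $d$ flags vary independently over open sets of flags.

We have $E_j(\hat p^l)=F^l_j\cap S_j(p)$. For each $j$, the condition that the subspaces $F^l_j\cap S_j(p)$, $1\le l\le j$, be lines spanning $S_j(p)$ is Zariski open and non-empty. So these conditions can be met for all $j$ by arbitrarily small perturbations.
\end{proof}

\end{document}
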